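# Weak error expansions to all orders for the stochastic heat equation with multiplicative space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Talay–Tubaro expansion, to all orders, for the weak error of Euler-type schemes for $\partial_tu=\partial_x^2u+f(u)+g(u)\dot W$ on the circle, where $\dot W$ is space-time white noise. The result covers the exponential Euler scheme and fully discrete finite difference schemes, including schemes with non-Gaussian increments. The expansion is in powers of the mesh size and its logarithm. Richardson extrapolation therefore gives arbitrarily high weak order, where the best known order in time was essentially $1/2$. Expectations can be computed to accuracy $\varepsilon$ at cost $O(\varepsilon^{-2-\delta})$ for every $\delta>0$. For nondegenerate Gaussian noise we also expand the joint densities of point values.

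## 1. Introduction and results

On $\mathbb T=\mathbb R/\mathbb Z$, consider the Itô equation
$$\partial_tu=\partial_x^2u+f(u)+g(u)\dot W,\qquad u(0)=u_0,\qquad 0\le t\le T. \tag{1.1}$$

For finite-dimensional SDEs, the weak error of the Euler scheme has a complete expansion in the time step $\tau$, so extrapolation gives any order. This is the theorem of Talay and Tubaro [TT]. Bally and Talay [BT] proved error expansions for measurable test functions and for densities. We prove analogues of these results for (1.1).

### Previous results

- Debussche [D] proved weak order $1/2-\varepsilon$ for the implicit Euler scheme, under restrictive assumptions on the diffusion coefficient. Wang [Wa] obtained this order for the exponential Euler scheme with additive noise, without Malliavin calculus.
- For nonlinear $g$, the order $1/2-\varepsilon$ is due to Hefter, Jentzen and Kurniawan [HJK] and to Bréhier and Debussche [BD]. To our knowledge, no scheme has been proved to exceed weak order $1/2$ in this setting.
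- For additive noise, accelerated schemes reach strong order $1-\varepsilon$ in time [DGK] and $3/2-\varepsilon$ in space [AGK]. No such improvement is possible for multiplicative noise. For $g(u)=u$, Davie and Gaines [DG] showed that every method using $n$ prescribed linear functionals of the noise has strong error at least $cn^{-1/6}$.
- Density and total variation rates of essentially $1/2$ are known for additive noise [CCHS, B].
- Extrapolation has been justified in space for linear SPDEs with smooth solutions [GK]. Giles [G2] studies it for the linear heat equation with additive white noise. Cui, Jin, Liu and Sheng [CJLS] prove a first-order expansion for wave equations with trace-class noise.

We know of no earlier expansion of the weak error for the nonlinear equation (1.1), even to first order.

### Setting

Throughout, $u_0\in C^\infty(\mathbb T)$, and $f,g$ are smooth with bounded derivatives of every order $\ge1$. The schemes have the form
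$$U_{n+1}=S\big(U_n+\tau f(U_n)+g(U_n)W_n\big),\qquad U_0=u_0,\qquad \tau=\lambda h^2=T/M, \tag{1.2}$$
with $\lambda>0$ fixed. Each $U_n$ is a function on a space $X_h$ carrying a probability measure $\mu_h$. There are two cases.

**(E) Exponential Euler**, as in [Wa, HJK]. Here $X_h=\mathbb T$ with Lebesgue measure, $\lambda=T$, $h=M^{-1/2}$ and $S=e^{\tau\partial_x^2}$. The noise $W_n$ is the increment of the cylindrical Wiener process over $[n\tau,(n+1)\tau]$.

**(L) Lattice schemes.** Here $h=1/N$, $T/\lambda\in\mathbb N$, and $X_h=h\mathbb Z/\mathbb Z$ with the uniform measure. We set
$$SV(x)=\sum_{j\in\mathbb Z}K(j)V(x-jh),\qquad W_n(x)=\sqrt{\tau/h}\;\xi_{n,x}.$$
The kernel $K$ is a symmetric probability distribution with all moments finite and variance $2\lambda$. We assume $|\hat K(\zeta)|<1$ for $\zeta\notin2\pi\mathbb Z$. The $\xi_{n,x}$ are i.i.d. with a fixed law of mean $0$ and variance $1$, with all moments finite.

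With $\Delta_h$ the discrete Laplacian, case (L) includes $S=(1-\tau\Delta_h)^{-1}$ as in [Gy], $S=e^{\tau\Delta_h}$ as in [ACQ], and $S=1+\tau\Delta_h$ when $\lambda<1/2$.

The observables are
$$\Phi_h(V)=\varphi\Big(V(x_1),\dots,V(x_d),\int\psi_1(x,V(x))\,d\mu_h,\dots,\int\psi_{d'}(x,V(x))\,d\mu_h\Big). \tag{1.3}$$
The points $x_i$ are distinct. The functions $\varphi,\psi_i$ are smooth, and they and all their derivatives grow at most polynomially. In case (L), the $x_i$ are rational and $N$ is a multiple of their common denominator $N_0$. In case (E), put $N_0=1$.

Only the values of $h$ just described are considered. This set is closed under division by positive integers. Write $\Phi_0$ for (1.3) with Lebesgue measure, and put
$$A(h)=\mathbb E\,\Phi_h(U_M),\qquad A(0)=\mathbb E\,\Phi_0(u(T)).$$
Finally, define the index set
$$\mathcal I=\{(0,0),(1,0)\}\cup\{(k,j)\in\tfrac12\mathbb N\times\mathbb N_0:\ k\ge\tfrac32,\ j\le3k\}.$$

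### Results

**Theorem 1.** There are real numbers $c_{k,j}$ such that, for every $R>0$, as $h\to0$,
$$A(h)=A(0)+\sum_{(k,j)\in\mathcal I,\ 0<k<R}c_{k,j}\,h^k\log^jh+O\big(h^R|\log h|^{3R}\big).$$
In case (E), and in case (L) with symmetric $\xi$, only integer $k$ occur.

For example, the exponential Euler error is $c\sqrt\tau+O(\tau|\log\tau|^6)$. Thus $2A(h/2)-A(h)$ already has order one in time, up to logarithms.

**Corollary 2.** For every $R>0$ there are weights $w_0,\dots,w_n$, depending only on $R$, such that
$$\sum_iw_iA(2^{-i}h)=A(0)+O(h^R).$$
For every $\delta>0$, and rational $x_i$, the number $A(0)$ can be computed with root mean square error $\varepsilon$ using $O(\varepsilon^{-2-\delta})$ arithmetic operations, function evaluations and random bits.

The previously known rates lead to costs of about $\varepsilon^{-5}$ for plain Monte Carlo and $\varepsilon^{-4}$ for multilevel Monte Carlo [G1].

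**Theorem 3.** Suppose that $\inf|g|>0$ and, in case (L), that $\xi$ is Gaussian. Then $(u(T,x_i))_{i\le d}$ has a density $\rho$, and for small $h$ the vector $(U_M(x_i))_{i\le d}$ has a density $\rho_h$. These are Schwartz functions. There are Schwartz functions $\rho_{k,j}$ such that, for every $R>0$,
$$\rho_h=\rho+\sum_{(k,j)\in\mathcal I,\ k\in\mathbb N,\ 0<k<R}\rho_{k,j}\,h^k\log^jh+O\big(h^R|\log h|^{3R}\big)$$
in every Schwartz seminorm. In particular, the expansion holds in total variation, and for every measurable test function of polynomial growth on $\mathbb R^d$.

Section 7 shows that $c_{1,0}$ can be nonzero, that logarithms do occur, and that Theorem 1 fails for general smooth functionals on $L^2$.

The results [D, Wa, HJK, BD] cover Dirichlet conditions, less regular data and general smooth functionals. We treat only the periodic problem with the data above. We do not track constants, and we do not claim that the bound $j\le3k$ is optimal.

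### Method

We switch off $f$ and $g$ in many very short time windows. An inclusion–exclusion formula recovers $A(h)$ from these modified schemes to any polynomial accuracy. Within a window the heat flow smooths the solution, so a modified scheme factors into short blocks with smooth input and output.

On each block a finite perturbation series is accurate to any prescribed order. Its terms are graph sums, which we expand in $h$. We then multiply the block expansions and let the windows shrink.

The graph analysis uses Hepp's sectors [H] and the Mellin transform argument familiar from push-forward theorems [Me]. The form of the expansion is the one found by Symanzik [S] in lattice perturbation theory. Iterated telescoping of transition operators is used for high-order schemes in [AB]. The short-time conditioning in Section 6 is inspired by [FP].

## 2. Preliminaries

### 2.1. Expansions

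Let $\mathcal P_R$ be the span of the functions $h^k\log^jh$ with $(k,j)\in\mathcal I$ and $k<R$. In the cases where Theorem 1 asserts integer powers, include only integer $k$. The space $\mathcal P_R$ is invariant under dilations of $h$, and $\mathcal P_R\mathcal P_{R'}\subset\mathcal P_{R+R'}$.

A nonzero element of $\mathcal P_R$ cannot vanish at every point $1/N$, as its dominant term shows. Since $\mathcal P_R$ is finite-dimensional, we obtain:

**(F)** The coefficients of $P\in\mathcal P_R$ are fixed linear combinations of finitely many values $P(1/N)$.

We also allow coefficients in a vector space.

**Lemma 4.** Let $H(h)$ take values in a Banach space. Let $h_i=q^{-i}h_0$ with $q\ge2$ an integer. Suppose there are $r,R>0$ and $P_i\in\mathcal P_R$ such that
$$\|H(h)-P_i(h)\|\le Ch_i^r\qquad\text{for all }i\text{ and all }h\le h_i.$$
Then $H(h)=P(h)+O(h^r|\log h|^{3R+1})$ for some $P\in\mathcal P_r$.

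*Proof.* By (F), the difference $D_i=P_{i+1}-P_i$ has coefficients $O(h_i^r)$ in the basis $(h/h_{i+1})^k\log^j(h/h_{i+1})$. Use superscripts $<$ and $\ge$ for the parts with $k<r$ and $k\ge r$. The series $P=P_0^<+\sum_iD_i^<$ converges coefficientwise. For $h_{n+1}<h\le h_n$,
$$H-P=(H-P_n)+P_0^{\ge}+\sum_{i<n}D_i^{\ge}-\sum_{i\ge n}D_i^<.$$
The first term and the last sum are $O(h^r)$. There are $O(|\log h|)$ other terms, each of size $O(h^r|\log h|^{3R})$. ∎

### 2.2. The discrete heat kernel

Let $p_t$ be the heat kernel on $\mathbb R$. For $t=n\tau>0$, set $G_h(t,x)=p_t(x)$ in case (E) and $G_h(t,x)=h^{-1}K^{*n}(x/h)$ in case (L). Set $G_h=0$ for $t\le0$. A bar denotes periodization in $x$. Thus $\bar G_h(n\tau,\cdot)$ is the kernel of $S^n$ with respect to $\mu_h$, for $n\ge1$.

Fix a smooth function $\theta$ that vanishes on $(-\infty,\frac12]$ and equals $1$ on $[1,\infty)$.

In case (L), fix an even smooth cutoff $\beta$, equal to $1$ near $0$ and supported in a small interval on which $\hat K>0$. Let $\omega$ be a smooth, even, $2\pi$-periodic function equal to $-\log\hat K$ on that interval. There $\omega(\zeta)/\zeta^2$ is smooth and positive, with value $\lambda$ at $0$.

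**Lemma 5.** There is a function $\Gamma(h,t,x)\in C^\infty(\mathbb R^3\setminus\{0\})$, even in $h$, such that $\Gamma(h,\cdot,\cdot)=G_h$ on the grid and
$$\Gamma(sh,s^2t,sx)=s^{-1}\Gamma(h,t,x)\quad(s>0),\qquad\Gamma(0,t,x)=1_{t>0}\,p_t(x).$$
With $\varrho=|h|+|t|^{1/2}$, for all $i,j,k,r\ge0$,
$$|\partial_h^i\partial_t^j\partial_x^k\Gamma|\le C\varrho^{\,r}(\varrho+|x|)^{-1-i-2j-k-r}. \tag{2.1}$$

*Proof.* Let $Q,Q'$ be Schwartz functions on $\mathbb R^2$, with $Q$ even in its first variable. Put
$$\Gamma=1_{t>0}\,t^{-1/2}Q(h/\sqrt t,x/\sqrt t)+1_{h\ne0}\,|h|^{-1}Q'(t/h^2,x/|h|). \tag{2.2}$$
This function is even in $h$, homogeneous, and smooth away from $0$. It vanishes to infinite order at $h=t=0$, $x\ne0$. Homogeneity then gives (2.1).

In case (E), take $Q(s,y)=\theta(1/(\lambda s^2))p_1(y)$ and $Q'=0$. In case (L), take
$$Q(s,y)=\theta\Big(\frac1{\lambda s^2}\Big)\frac1{2\pi}\int\beta(s\eta)\,e^{-\omega(s\eta)/(\lambda s^2)}e^{i\eta y}\,d\eta .$$
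This is smooth and compactly supported in $s$, with values in the Schwartz space in $y$, and $Q(0,\cdot)=p_1$.

At $(t,x)=(n\tau,jh)$, the kernel $G_h$ differs from the first term of (2.2) by $h^{-1}$ times
$$1_{n\ge1}\frac1{2\pi}\int_{-\pi}^\pi(1-\beta(\zeta))\hat K(\zeta)^ne^{ij\zeta}\,d\zeta .$$
Since $|\hat K|\le1-c$ on the support of the integrand, integration by parts shows that this sequence decreases rapidly in $(n,j)$. It therefore equals $Q'(\lambda n,j)$ for some Schwartz function $Q'$. ∎

### 2.3. Stability

For a Banach space $X$, let $\mathcal F(X)$ consist of the smooth functions $\Phi:X\to\mathbb R$ satisfying
$$\|D^r\Phi(V)\|\le C_r(1+\|V\|)^{C_r}\qquad(r\ge0)$$
for some sequence $(C_r)$. A family of functionals, possibly on different spaces, is *bounded* if one sequence $(C_r)$ works for all of them. For instance, the $\Phi_h$ form a bounded family on the spaces $C(X_h)$ with the supremum norm.

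A family of linear operators $B$ between such spaces of functionals is $O(\epsilon)$ if $\epsilon^{-1}B$ takes bounded families to bounded families. Here $\epsilon>0$ may vary with the member of the family. These bounds add under sums, and they multiply under compositions with a fixed number of factors.

Let $\chi:[0,T]\to[0,1]$ be any function and let $a\in[0,1]$. Consider the scheme with coupling $a\chi$:
$$U_{n+1}=S\big(U_n+a\chi(n\tau)[\tau f(U_n)+g(U_n)W_n]\big). \tag{2.3}$$
Start it at any grid time from $V\in C(X_h)$ and run it for a time $t\le T$. Call the result $U$, and put $Q_a\Phi(V)=\mathbb E\Phi(U)$. We write $\|\cdot\|_p$ for the $L^p(\Omega)$ norm.

**Lemma 6.** Let $j,r\ge0$, $p<\infty$ and $\|V_i\|\le1$. Then $Z=\partial_a^jD_V^rU[V_1,\dots,V_r]$ satisfies
$$\sup_x\|Z(x)\|_p\le Ct^{j/4}(1+\|V\|)^C,\qquad\big\|\sup_x|Z(x)|\big\|_p\le Ct^{j/8}(1+\|V\|)^C.$$
Consequently $\partial_a^jQ_a=O(t^{j/8})$. All bounds are uniform in $h,a,\chi$ and the time interval.

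*Proof.* We may take $p>4$ and start at time $0$. In case (L) we have $|\hat K(\zeta)|\le e^{-c\zeta^2}$ on $[-\pi,\pi]$. In both cases, Parseval's identity therefore gives
$$\|\bar G_h(s,\cdot)\|_{L^2(\mu_h)}^2\le Cs^{-1/2},\qquad\|\bar G_h(s,x-\cdot)-\bar G_h(s,x'-\cdot)\|_{L^2(\mu_h)}^2\le C|x-x'|^{1/2}s^{-3/4}.$$
For adapted fields $F,H$, put
$$\mathcal J_n[F,H]=\sum_{i<n}\chi(i\tau)S^{n-i}(\tau F_i+H_iW_i),\qquad y_i=\sup_x\big(\|F_i(x)\|_p+\|H_i(x)\|_p\big).$$
Apply the Burkholder and Minkowski inequalities, ordering the variables $\xi_{i,x}$ lexicographically in case (L). This gives
$$\sup_x\|\mathcal J_n(x)\|_p^2\le C\tau\sum_{i<n}((n-i)\tau)^{-1/2}y_i^2. \tag{2.4}$$
For $n\tau\le t$ it also gives $\|\mathcal J_n(x)-\mathcal J_n(x')\|_p\le C|x-x'|^{1/4}t^{1/8}\max_{i<n}y_i$. Kolmogorov's criterion, applied after linear interpolation in case (L), yields
$$\big\|\sup_x|\mathcal J_n(x)|\big\|_p\le Ct^{1/8}\max_{i<n}y_i. \tag{2.5}$$

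By induction on $n$, using (2.5), Taylor's formula and Hölder's inequality, the map $(a,V)\mapsto U_n$ is smooth into every $L^p(\Omega;C(X_h))$.

We have $U_n=S^nV+a\mathcal J_n[f(U),g(U)]$. The first bound for $j=r=0$ follows from (2.4) and the discrete Gronwall lemma with kernel $s^{-1/2}$. For $j+r\ge1$, differentiation gives
$$Z_n=1_{(j,r)=(0,1)}S^nV_1+a\mathcal J_n[f'(U)Z,g'(U)Z]+\mathcal J_n[F,H].$$
Here $F,H$ are sums of products of lower-order derivatives of $U$, with coefficients growing at most linearly in $U$. Each product contains at least $j-1$ derivatives in $a$.

By induction on $j+r$, these fields satisfy $y_i\le Ct^{(j-1)_+/4}(1+\|V\|)^C$. Now (2.4) and Gronwall's lemma give the first bound, and (2.5) gives the second. The statement about $Q_a$ follows from the chain rule and Hölder's inequality. ∎

**Lemma 7.** Suppose that all products of consecutive operators among $X_1,\dots,X_m$, and among $Y_1,\dots,Y_m$, are $O(1)$, uniformly in $m$. Suppose also that $X_i-Y_i=O(\epsilon)$. For $I\subset\{1,\dots,m\}$, let $Z_I$ be the ordered product with factor $X_i-Y_i$ for $i\in I$ and $Y_i$ otherwise. Then, for fixed $L$,
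$$X_1\cdots X_m=\sum_{|I|<L}Z_I+O\big((m\epsilon)^L\big).$$

*Proof.* Iterate $L$ times the identity
$$X_1\cdots X_m=Y_1\cdots Y_m+\sum_iY_1\cdots Y_{i-1}(X_i-Y_i)X_{i+1}\cdots X_m.$$
The remainder has at most $m^L$ terms. Each is a composition of $L$ differences and $L+1$ consecutive products. ∎

## 3. Expansion of graph sums

**Lemma 8.** Let $F\in C^\infty([0,1]^{n+1})$, let $\alpha_0,\dots,\alpha_n\in\frac12\mathbb N_0$, and let $0<R\notin\frac12\mathbb N$. For $0<\epsilon<1$, put
$$J(\epsilon)=\int_{r_0\cdots r_n=\epsilon}F(r)\prod_{j=0}^nr_j^{\alpha_j}\ \frac{dr_1}{r_1}\cdots\frac{dr_n}{r_n}.$$
Then, for some $\nu=\nu(n,R)$,
$$J(\epsilon)=\sum_{k<R}\epsilon^kP_k(\log\epsilon)+O(\epsilon^R\|F\|_{C^\nu}).$$
The coefficients of the polynomials $P_k$ are bounded linear functionals of $F\in C^\nu$. The degree of $P_k$ is less than the number of indices $j$ such that
$$k-\alpha_j\in\mathbb N_0\quad\text{and}\quad\partial_{r_j}^{k-\alpha_j}F\big|_{r_j=0}\not\equiv0. \tag{3.1}$$
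In particular, $P_k=0$ if there is no such index. If $\alpha_0=0$ and all other $\alpha_j$ are positive, then
$$P_0=\int F(0,r_1,\dots,r_n)\prod_{j\ge1}r_j^{\alpha_j-1}dr_j.$$

*Proof.* For $n=0$ this is Taylor's formula. For $n\ge1$ and $\operatorname{Re}z<0$,
$$\int_0^1\epsilon^{-z-1}J(\epsilon)\,d\epsilon=\int_{[0,1]^{n+1}}F(r)\prod_jr_j^{\alpha_j-z-1}\,dr.$$
Repeated integration by parts continues each functional $H\mapsto\int_0^1r^{\alpha_j-z-1}H(r)\,dr$ meromorphically. Its poles are simple and lie at $z=\alpha_j+i$, $i\in\mathbb N_0$, with residue $-H^{(i)}(0)/i!$. In any vertical strip it is $O(|\operatorname{Im}z|^{-1})$, with a bound involving finitely many derivatives of $H$.

Hence the Mellin transform above is $O(|\operatorname{Im}z|^{-n-1}\|F\|_{C^\nu})$ for $-1\le\operatorname{Re}z\le R$. The order of its pole at $k$ is at most the number of indices satisfying (3.1). Apply Mellin inversion and move the contour to $\operatorname{Re}z=R$. ∎

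Let $\ell>0$ be small. Let $\Psi$ be a smooth function of $h\in[-\ell,\ell]$ and of finitely many space-time points. Define $\|\Psi\|_{(\nu)}$ as the largest supremum norm obtained by applying at most $\nu$ of the operators $\ell\partial_h$, $\ell^2\partial_t$, $\ell\partial_x$ to $\Psi$. We call $\Psi$ *regular of size $B$* if it is even in $h$ and $\|\Psi\|_{(\nu)}\le C_\nu B$ for every $\nu$.

We consider finite directed acyclic graphs, with multiple edges allowed. Each *internal* vertex $v$ carries an integer $q_v\ge2$ that is at least its out-degree. Its position $z_v=(t_v,x_v)$ is integrated over $\tau\mathbb Z\times X_h$ against $dz=(\tau\cdot\text{counting measure})\otimes\mu_h$.

A graph may have one, but not both, of the following additional features.

- *Initial type.* Every vertex is restricted to $t_v\ge0$.
- *Final type.* There are also *terminal* vertices, which have time $T$ and no outgoing edges. The spatial position of each is either integrated against $\mu_h$ or pinned at one of $x_1,\dots,x_d$. Distinct pinned vertices use distinct points.

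Put $\alpha_0=\frac32\sum_v(q_v-2)$. For smooth $\Psi$, even in $h$ and supported in $-1\le t_v\le T+1$, define
$$\Sigma(h)=h^{\alpha_0}\int\Psi(h,z)\prod_{v\to v'}\bar G_h(z_{v'}-z_v)\,dz. \tag{3.2}$$
When $\mathcal P_R$ is restricted to integer powers, we assume that all $q_v$ are even.

**Proposition 9.** Fix a graph with $e$ edges and let $0<R\notin\frac12\mathbb N$. There are $C,\nu$ such that, for all sufficiently small $\ell$, there is $P\in\mathcal P_R$ with
$$|\Sigma(h)-P(h)|\le C\ell^{-e}(h/\ell)^R\|\Psi\|_{(\nu)}\qquad(h\le\ell^2).$$
The coefficients of $P$ are linear in $\Psi$ and continuous for $\|\cdot\|_{(\nu)}$. The constant term vanishes if $\alpha_0>0$. If $\alpha_0=0$, it depends only on the graph, $\ell$ and $\Psi(0,\cdot)$, and not on the scheme.

*Proof.* **Step 1: scales.** Replace $G_h$ by $\Gamma$. In the initial type, replace each indicator $1_{t_v\ge0}$ by the cutoff
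$$\Theta(h,t_v)=\theta\big(1+t_v/(\lambda h^2)\big),$$
which agrees with it on the grid. With $\Theta(0,t)=1_{t>0}$, this function is even in $h$, homogeneous of degree $0$, and smooth away from $(0,0)$.

Choose $\Xi\in C_c^\infty((-1,1)^3)$, even in the first variable and equal to $1$ near $0$. Put $\Xi_s=\Xi(h/s,t/s^2,x/s)$. For $0<h\le\ell$ we have $\Xi_\ell=\int_h^\ell s\partial_s\Xi_s\,ds/s$. By homogeneity,
$$\Gamma=(1-\Xi_\ell)\Gamma+\int_h^\ell s^{-1}\gamma(h/s,t/s^2,x/s)\,\frac{ds}s, \tag{3.3}$$
where $\gamma=\Gamma\,(s\partial_s\Xi_s)|_{s=1}$. This function belongs to $C_c^\infty((-1,1)^3)$ and is even in its first variable. Decompose $\Theta$ in the same way, without the variable $x$ and the factor $s^{-1}$.

Expand the product in (3.2). By (2.1), the periodization of $(1-\Xi_\ell)\Gamma$ is regular of size $\ell^{-1}$. The corresponding part of $\Theta$ is regular of size $1$. Absorb these factors into $\Psi$, at a total cost of at most $C\ell^{-e}$.

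Call the $n$ remaining factors *short*. Split their scale integrals into $n!$ sectors. In a given sector, number the factors so that
$$h=s_0\le s_1\le\dots\le s_n\le s_{n+1}=\ell.$$
Put $r_j=s_j/s_{j+1}$ for $0\le j\le n$. Then $s_j=\ell r_j\cdots r_n$ and $r_0\cdots r_n=h/\ell$.

**Step 2: coordinates.** Form a time graph and a space graph. The time graph has the internal vertices and one fixed node, which represents time $0$ in the initial type and all terminal vertices in the final type. The space graph has all the vertices, and its fixed nodes are the pinned ones. Each short edge gives a link in both graphs. Each short cutoff gives a time link from its vertex to the fixed node.

On the support of the integrand, each spatial component has diameter at most $e\ell$. For small $\ell$ it therefore lifts to $\mathbb R$, and the term vanishes if a component contains two pinned vertices. Discard such terms.

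Go through the short factors in order, and retain each link that does not close a cycle in its graph. Use as coordinates the differences along retained links, together with one free coordinate for each component with no fixed node. This change of variables is unimodular, so it preserves the product measure.

The free coordinates occur only in $\Psi$. By Poisson summation, replacing their sums by integrals produces an error smaller than every power of $h/\ell$, times $\ell^{-e}$ and a norm of the original $\Psi$. The short factors do not affect this conclusion: their total size is $O(h^{-n})$, and $h^{-1}\le(\ell/h)^2$. We make this replacement.

Write a retained difference belonging to factor $j$ as $s_j^2y$ for time, or $s_jy$ for space. Each new variable $y$ lies in $[-1,1]$. The sector contributes
$$\ell^{\alpha_n}\int_{r_0\cdots r_n=h/\ell}F(r)\prod_{j=0}^nr_j^{\alpha_j}\ \frac{dr_1}{r_1}\cdots\frac{dr_n}{r_n}. \tag{3.4}$$
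Counting only the first $j$ short factors, the exponents are
$$\alpha_j=\alpha_0+2\,\#\{\text{retained time links}\}+\#\{\text{retained space links}\}-\#\{\text{edges}\}.$$
The function $F$ is the product of $\Psi$ and the compactly supported functions from Step 1, integrated in the free coordinates and summed in the variables $y$. These sums are normalized Riemann sums, with spacing $\lambda(h/s_j)^2$ in time and $h/s_j$ in space. In case (E), the spatial sums are integrals.

**Step 3: smoothness of $F$.** Each difference occurring in factor $j$ is a signed sum of retained differences from factors $i\le j$. The arguments of factor $j$ are therefore $h/s_j=r_0\cdots r_{j-1}$ and signed sums of terms $(s_i/s_j)^2y$ or $(s_i/s_j)y$ with $i\le j$. All of these are polynomials in $(r,y)$.

The arguments of $\Psi$ are also polynomials in $(r,y)$. Differentiating them produces the scaled derivatives $\ell\partial_h,\ell^2\partial_t,\ell\partial_x$. Thus the summand is smooth for $r$ in the closed cube, compactly supported in $y$, and even in $r_0$.

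For a smooth compactly supported function $H$, Poisson summation gives
$$\sigma\sum_{y\in\sigma\mathbb Z}H(y)=\sum_{k\in\mathbb Z}\hat H(2\pi k/\sigma).$$
The right side is smooth up to $\sigma=0$, where it agrees with $\int H$ to infinite order. This holds jointly in any parameters on which $H$ depends smoothly. Each derivative is bounded by finitely many derivatives of $H$.

Apply this to each variable $y$. Every spacing is a monomial in $r$ that vanishes at $r_0=0$. In terms of the original $\Psi$, we obtain for every $\nu$ some $\nu'$ with
$$\|F\|_{C^\nu([0,1]^{n+1})}\le C\ell^{-e}\|\Psi\|_{(\nu')},\qquad\partial_{r_0}F\big|_{r_0=0}=0. \tag{3.5}$$

**Step 4: power counting.** We claim that, for $j\ge1$,
$$\alpha_j\ge\max(1,j/3),\qquad\text{and}\qquad\alpha_j=1\ \Longrightarrow\ j=2. \tag{3.6}$$

Keep all vertices, but only the edges among the first $j$ short factors. In each component with no terminal vertex, choose a vertex with no outgoing edge. Acyclicity makes this possible. Call all other internal vertices *ordinary*.

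Every kept edge starts at an ordinary vertex. Let $o_v\le q_v$ be the number starting at $v$. Let $c$ be the number of components that carry a cutoff among the first $j$ factors.

The retained links form spanning forests. So the number of retained time links equals the number of ordinary vertices plus $c$. The number of retained space links is at least the number of ordinary vertices. Hence
$$\alpha_j\ge\sum_{v\text{ ordinary}}\Big(\frac{3q_v}2-o_v\Big)+2c,\qquad j\le\sum_{v\text{ ordinary}}(o_v+1)+c.$$
For $q\ge2$ and $o\le q$,
$$\frac{3q}2-o\ge\frac q2\ge\max\Big(1,\frac{o+1}3\Big).$$
This proves the inequality in (3.6). If $\alpha_j=1$, then $c=0$ and there is exactly one ordinary vertex, with $q_v=o_v=2$. Thus $j=2$.

**Step 5: conclusion.** Apply Lemma 8 to (3.4), noting that $\alpha_0\in\frac32\mathbb N_0$ and $\alpha_j\in\alpha_0+\mathbb Z$. By (3.5) and (3.6), condition (3.1) can hold:

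- for $k=0$, only when $j=0$ and $\alpha_0=0$;
- for $k=\frac12$, never;
- for $k=1$, only when $j=2$;
- for general $k$, only when $0\le j\le3k$.

So only indices in $\mathcal I$ occur. If all $q_v$ are even, all the powers are integers.

Finally, at $r_0=0$ all Riemann sums are integrals. There $F$ involves only $\Psi(0,\cdot)$, the heat kernel, the indicator $1_{t>0}$ and $\Xi$. This proves the assertion about the constant term. ∎

## 4. Cutting the time interval

Let $m$ be a large multiple of $N_0$, and set
$$\ell=m^{-8},\qquad t_i=iT/m\quad(0<i<m).$$
All estimates in this section are uniform in $m$ and in $h\le\ell^2$. The notation $O(h^\infty)$ means $O(h^p)$ for every $p$.

### 4.1. Switching off the coupling

Fix a smooth function $\chi_*:\mathbb R\to[0,1]$ that vanishes on $[-2,2]$ and equals $1$ outside $[-3,3]$. Put $\chi_i(t)=\chi_*((t-t_i)/\ell^2)$. For $I\subset\{1,\dots,m-1\}$, let $A_I(h)$ be the analogue of $A(h)$ for the scheme (2.3) with $a=1$ and $\chi=\prod_{i\notin I}\chi_i$.

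Split $[0,T]$ at grid times into $m-1$ intervals, the $i$-th containing the window $|t-t_i|\le3\ell^2$ in its interior. Let $X_i$ and $Y_i$ be the transition operators on this interval with couplings $1$ and $\chi_i$.

The two schemes differ only during a time of length at most $7\ell^2$. By Lemma 6, over that time both transition operators are within $O(\ell^{1/4})$ of the free operator $Q_0$. Hence $X_i-Y_i=O(m^{-2})$. Lemma 6 also bounds all consecutive products.

Apply Lemma 7 and expand the differences. For each fixed $L$ this gives
$$A(h)=\sum_{|I|<L}c_IA_I(h)+O(m^{-L}),\qquad\sum_{|I|<L}|c_I|\le Cm^L. \tag{4.1}$$
The integers $c_I$ do not depend on $h$. For $L=1$ the formula reads $A=A_\emptyset+O(1/m)$.

### 4.2. Factorization into blocks

Fix $I$ with $|I|<L$. We call the times $t_i$ with $i\notin I$ *cuts*. They divide $[0,T]$ into at most $m$ blocks, each of length at most $LT/m$.

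At a cut $t_i$, put $n_\pm=\lfloor(t_i\pm\frac32\ell^2)/\tau\rfloor$. Between steps $n_-$ and $n_+$ the evolution is free. We factor it through $C(\mathbb T)$, a space independent of $h$:
$$S^{n_+-n_-}=\mathrm{In}_i\,\mathrm{Out}_i,\qquad\mathrm{Out}_i:C(X_h)\to C(\mathbb T),\qquad\mathrm{In}_i:C(\mathbb T)\to C(X_h). \tag{4.2}$$

In case (E), use the heat flows from $n_-\tau$ to $t_i$ and from $t_i$ to $n_+\tau$.

In case (L), choose an even function $b\ge0$ in $C_c^\infty((-2\pi,2\pi))$ with $\sum_jb(\zeta+2\pi j)^2=1$. Write $t_i/\tau=n_*+\vartheta$ with $n_*\in\mathbb Z$ and $0\le\vartheta<1$. Consider the Fourier multipliers
$$b\,\hat K^{\,n_*-n_-}e^{-\vartheta\omega}\qquad\text{and}\qquad b\,\hat K^{\,n_+-n_*}e^{\vartheta\omega},$$
evaluated at $\zeta=2\pi kh$ on the $k$-th mode. Define $\mathrm{Out}_iV$ by applying the first to the measure $V\mu_h$. Define $\mathrm{In}_iV$ by applying the second to $V$ and restricting to $X_h$. Summing over modes that are congruent modulo $N$ gives (4.2).

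Up to $O(h^\infty)$ in operator norm, we have
$$\begin{aligned}S^{n-n_+}\mathrm{In}_iV&=\bar\Gamma(h,n\tau-t_i,\cdot)*V&&(n\ge n_+),\\ \mathrm{Out}_iS^{n_--n}V&=\bar\Gamma(h,t_i-n\tau,\cdot)*(V\mu_h)&&(n\le n_-).\end{aligned} \tag{4.3}$$
To the same accuracy, applying $\mathrm{In}_i$, then the free flow, then $\mathrm{Out}_j$ at a later cut is convolution with $\bar\Gamma(h,t_j-t_i,\cdot)$.

In case (E) these statements are exact. To check them in case (L), let $t\ge\ell^2$ be the elapsed time, so that $t/\tau\ge c/h$. By (2.2), $\bar\Gamma(h,t,\cdot)$ is the kernel of the multiplier $\beta e^{-t\omega/\tau}$, up to $O(h^\infty)$. On a fixed neighbourhood of $\zeta=0$, the multipliers of the scheme equal $e^{-t\omega/\tau}$ and there is no aliasing. The remaining $O(1/h)$ modes are damped by $O(e^{-c/h})$. This proves the statements.

By (4.3) and (2.1), the maps $\mathrm{In}_i$ and $\mathrm{Out}_i$ are uniformly bounded.

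For a block between consecutive cuts $t_i<t_j$, define an operator on $\mathcal F(C(\mathbb T))$ by
$$B^h\Phi(V)=\mathbb E\,\Phi\big(\mathrm{Out}_j\,U(\mathrm{In}_iV)\big).$$
Here $U$ is the scheme run from the step $n_+$ of $t_i$ to the step $n_-$ of $t_j$.

For the first block, start instead from $u_0$ at time $0$. The operator then takes values in $\mathcal F(\{0\})=\mathbb R$. For the last block, let the operator send $1\in\mathbb R$ to the functional $V\mapsto\mathbb E\Phi_h(U_M(\mathrm{In}_iV))$. By (4.2) and the Markov property,
$$A_I(h)=B_1^h\cdots B_{m'}^h1,\qquad m'\le m. \tag{4.4}$$

A product of consecutive blocks is a single run of (2.3), with at most one map $\mathrm{In}$ and one map $\mathrm{Out}$. By Lemma 6, all such products are $O(1)$.

### 4.3. Expansion of one block

**Proposition 10.** Fix $L$ and an integer $p\ge1$. There is $R$ such that every block satisfies
$$B^h=\sum_{(k,j)\in\mathcal I,\ k<R}(h/\ell^2)^k\log^j(h/\ell^2)\,C_{k,j}+O(\ell^p)\qquad(h\le\ell^2).$$
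The sum belongs to $\mathcal P_R$. The operators $C_{k,j}$ are independent of $h$ and are $O(1)$, uniformly in $m$ and the block. The operator $C_{0,0}$ can be taken to be the same for all the schemes.

*Proof.* **Truncation.** Insert the parameter $a$ as in (2.3), and take the Taylor polynomial of $B^h$ at $a=0$ of degree less than $J=64p$. By Lemma 6, the remainder at $a=1$ is $O(m^{-J/8})=O(\ell^p)$. It remains to expand finitely many Taylor coefficients.

**Trees.** Let $w$ be the free solution on the block, and put $\xi^h(n\tau,x)=W_n(x)/\tau$. The scheme is
$$U(z)=w(z)+a\int\bar G_h(z-z')\chi(t')\big[f(U(z'))+g(U(z'))\xi^h(z')\big]dz',$$
where $t'$ is restricted to the block.

Repeated differentiation at $a=0$ expresses each Taylor coefficient of $U$ of positive order as a finite sum over rooted trees, with universal numerical coefficients. A vertex $v$ with $c$ children carries either
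$$\chi(t_v)f^{(c)}(w(z_v))\qquad\text{or}\qquad\chi(t_v)g^{(c)}(w(z_v))\,\xi^h(z_v).$$
A factor $\bar G_h$ joins each child to its parent, and joins the root to $z$.

By the chain rule, a Taylor coefficient of $B^h\Phi(V)$ is a finite sum of expectations of $D^r\Phi$, with $r<J$. This derivative is taken at the free output and applied to the outputs of $r$ trees.

**Graphs.** Compute these expectations by the moment–cumulant formula. It partitions the noise vertices into groups of sizes $q\ge2$ and identifies the positions in each group. A group contributes the factor
$$\kappa_q(\tau h)^{q/2-1}=\kappa_q\lambda^{q/2-1}h^{3(q-2)/2},$$
where $\kappa_q$ is the $q$-th cumulant of $\xi$. In case (E) this is Wick's formula, with pairs only. It can be justified by mollifying the noise in space, since all kernels are smooth for fixed $h$. For symmetric $\xi$, only even $q$ occur.

A merged vertex has at most $q$ outgoing edges, and we set $q_v=q$. For drift vertices we set $q_v=2$. Graphs with a directed cycle contribute zero, because $G_h=0$ for $t\le0$. We now put every other term in the form (3.2).

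**The free solution.** Suppose the block starts at a cut $t_i$. By (4.3), replace $w$ by
$$w(h,t,\cdot)=\bar\Gamma(h,t-t_i,\cdot)*V.$$
For $t-t_i\ge\ell^2$, every scaled derivative of this kernel is bounded in $L^1(\mathbb T)$, by (2.1). So $w$ is regular of size $\|V\|$ there.

In the first block, use $w=e^{t\partial_x^2}u_0$ in case (E). In case (L), use
$$w(h,t,x)=\sum_k\hat u_0(k)\,\beta(2\pi kh)\,e^{-t\omega(2\pi kh)/(\lambda h^2)}e^{2\pi ikx}.$$
Since $\hat u_0$ decreases rapidly, this function is regular of size $1$. It agrees with the free solution and the free output up to $O(h^\infty)$. Extend it to $t<0$ by a fixed continuous linear extension operator for smooth functions.

Extend the coupling of the block by zero beyond its cuts. At an endpoint $0$ or $T$, extend it smoothly so that it vanishes at distance $\ell^2$ from $[0,T]$.

**Blocks ending at a cut $t_j$.** Let $v_1,\dots,v_r$ be the roots. By (4.3), we obtain (3.2), where $\Psi$ is a constant multiple of
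$$D^r\Phi\big(w(h,t_j,\cdot)\big)\Big[\bar\Gamma(h,t_j-t_{v_1},\cdot-x_{v_1}),\dots,\bar\Gamma(h,t_j-t_{v_r},\cdot-x_{v_r})\Big]$$
times the vertex factors $\chi f^{(c)}(w)$ and $\chi g^{(c)}(w)$. On the support of $\chi$ we have $t_j-t_v\ge2\ell^2$, so each displayed kernel is regular of size $\ell^{-1}$. For the first block the graph is of initial type.

**The last block.** Differentiating (1.3) gives derivatives of $\varphi$, multiplied by point evaluations and by integrals of the form
$$\int\partial_u^k\psi_i(x,w(h,T,x))\,V_1(x)\cdots V_k(x)\,d\mu_h .$$
Each evaluation point or integration variable becomes a terminal vertex, which receives edges from the corresponding roots. Every internal vertex has a directed path to a terminal vertex, so the restriction $t_v<T$ is automatic.

Inside the arguments of the derivatives of $\varphi$, replace $\mu_h$ by Lebesgue measure. By Poisson summation and $h/\ell\le h^{1/2}$, this changes them by $O(h^\infty)$. We obtain (3.2) with a graph of final type.

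**Conclusion.** Each term contains a bounded number of kernels, each of size $O(1/h)$. The replacements above therefore change the operator by $O(h^\infty)$.

In all cases $\Psi$ is even in $h$. For $\Phi$ in a bounded family and $\|V_i\|\le1$, the chain rule gives
$$\big\|D_V^s\Psi[V_1,\dots,V_s]\big\|_{(\nu)}\le C_{s,\nu}\,\ell^{-J}(1+\|V\|)^{C_{s,\nu}}.$$
The power of $\ell$ does not depend on $s$ or $\nu$.

Apply Proposition 9 to $\Psi$ and its derivatives in $V$. Since $h/\ell\le\ell$, the operator remainder is $O(\ell^{R-e-J})$. There are finitely many graphs, so we can choose $R$ to make every such remainder $O(\ell^p)$. Dilation invariance of $\mathcal P_R$ gives the stated form.

Since $B^h=O(1)$, the resulting sum is $O(1)$ at each point $h=\ell^2/N$. By (F), $C_{k,j}=O(1)$.

Finally, only graphs with all $q_v=2$ contribute to $C_{0,0}$. Their coefficients are universal, because $\kappa_2=1$. The functions $\Psi(0,\cdot)$ are also the same for all schemes. The last assertion now follows from Proposition 9. ∎

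## 5. Proofs of Theorem 1 and Corollary 2

**Existence of the expansion.** Fix $L$, and apply Proposition 10 with $p=L$. Put $h_*=\ell^3=m^{-24}$. For $h\le h_*$ we have $h/\ell^2\le\ell$, so every block satisfies
$$B^h=C_{0,0}+O(\ell). \tag{5.1}$$

Apply Lemma 7 to (4.4), with $X_i=B_i^h$, $Y_i=B_i^{h_*}$ and $\epsilon=\ell$. The remainder is $O(m^{-7L})$. Each of the $O(m^L)$ main terms contains fewer than $L$ factors that depend on $h$. These are separated by products that are $O(1)$ and independent of $h$.

Replace each such factor by its expansion from Proposition 10. The total error is $O(m^L\ell^L)=O(m^{-7L})$. Thus, for $h\le h_*$, the function $A_I$ agrees with an element of $\mathcal P_{LR}$ up to $O(m^{-7L})$.

By (4.1), there is $P_m\in\mathcal P_{LR}$ such that
$$|A(h)-P_m(h)|\le Cm^{-L}=Ch_*^{L/24}\qquad(h\le h_*).$$
Neither $C$ nor $R$ depends on $m$. Lemma 4, applied along $m=2^im_0$, gives an expansion of $A$ with remainder $O(h^r)$ for every $r<L/24$.

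Since $L$ is arbitrary and asymptotic coefficients are unique, $A$ has an expansion to all orders. The remainder stated in Theorem 1 follows by truncating a longer expansion.

**The constant term in case (E).** The mild solution $u$ has bounded moments and is uniformly continuous in $L^2(\Omega)$ on $[0,T]\times\mathbb T$; see [Wl]. The scheme satisfies the same mild equation, with the kernel $\bar p_s$ replaced by $\bar p_{\tau\lceil s/\tau\rceil}$ and the coefficients frozen at grid times. By dominated convergence,
$$\int_0^T\|\bar p_{\tau\lceil s/\tau\rceil}-\bar p_s\|_{L^2}^2\,ds\to0.$$
By Itô's isometry, $e_n=\sup_x\|U_n(x)-u(n\tau,x)\|_2^2$ therefore satisfies
$$e_n\le o(1)+C\tau\sum_{i<n}((n-i)\tau)^{-1/2}e_i,$$
uniformly in $n$. Gronwall's lemma gives $e_M\to0$. Together with the moment bounds, this gives $A(h)\to A(0)$.

**The constant term in case (L).** Compare with scheme (E) at the same $h\le m^{-24}$. The operators $C_{0,0}$ coincide, so by (5.1) corresponding blocks differ by $O(\ell)$. Lemma 7 and (4.1), both with $L=1$, give
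$$A^{(L)}(h)-A^{(E)}(h)=O(m\ell+1/m).$$
Let $h\to0$ and then $m\to\infty$. The two constant terms agree, and Theorem 1 is proved. ∎

**Proof of Corollary 2.** Let $(\mathsf DH)(h)=H(h/2)$. The operator $(\mathsf D-2^{-k})^{j+1}$ annihilates $h^k\log^jh$. Define the weights by
$$\sum_iw_iz^i=\prod_{k\in\frac12\mathbb N,\ 1\le k\le R}\Big(\frac{z-2^{-k}}{1-2^{-k}}\Big)^{\lfloor3k\rfloor+1}.$$
They sum to $1$ and remove every term with $0<k\le R$.

For the cost bound, use $S=1+\tau\Delta_h$ with $\lambda<1/2$, and take $\xi=\pm1$. One sample of the extrapolated estimator costs $O(h^{-3})$. Its variance is bounded, by Lemma 6. Take $h\asymp\varepsilon^{1/R}$ and $O(\varepsilon^{-2})$ independent samples. The total cost is $O(\varepsilon^{-2-3/R})$. ∎

## 6. Proof of Theorem 3

Put $Y_h=(U_M(x_i))_{i\le d}$. We first show that, for every $r$ and uniformly in small $h$,
$$|\mathbb Ee^{i\zeta\cdot Y_h}|\le C_r(1+|\zeta|)^{-r}. \tag{6.1}$$

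Let $|\zeta|$ be large, and put $\hat\zeta=\zeta/|\zeta|$. Let $t$ be the smallest multiple of $\tau$ with $t\ge1/|\zeta|$. Condition on the state $V$ at time $T-t$. The constants in the upper bounds below grow polynomially in $\|V\|$. By Lemma 6 they can be averaged at the end.

Taylor expansion in the coupling $a$ on $[T-t,T]$ gives
$$\hat\zeta\cdot Y_h=H_0+\dots+H_{J-1}+\mathcal R,\qquad\|H_j\|_p\le Ct^{j/4},\qquad\|\mathcal R\|_p\le Ct^{J/4},$$
by Lemma 6. Each $H_j$ lies in the sum of the Wiener chaoses of order at most $j$. In particular, $H_1$ is a constant plus $\sigma Z$, with $Z$ standard normal, and
$$\sigma^2\ge(\inf g^2)\,\tau\sum_{n=1}^{t/\tau}\sum_{i,i'}\hat\zeta_i\hat\zeta_{i'}\,\bar G_h(2n\tau,x_i-x_{i'}).$$
The Fourier representation gives $\bar G_h(2n\tau,0)\ge c(n\tau)^{-1/2}$. The off-diagonal terms are bounded, by (2.1). Since $t$ is small, $\sigma^2\ge ct^{1/2}$.

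If $t=\tau$, then $\hat\zeta\cdot Y_h=H_0+H_1$ is conditionally Gaussian. The conditional characteristic function is then at most $\exp(-c|\zeta|^{3/2})$ in modulus.

Otherwise $t\le2/|\zeta|$. The sum $H=\sum_{j<J}H_j$ is a polynomial in $Z$ of degree less than $J$, with coefficients independent of $Z$. Condition on these coefficients and use equivalence of norms on polynomials of bounded degree. This gives
$$\partial_ZH=\sigma(1+\eta),$$
where $\eta$ and all its derivatives in $Z$ are $O(t^{1/4})$ in every $L^p$.

Let $\Lambda$ be a smooth cutoff supported in $[-\frac12,\frac12]$ and equal to $1$ near $0$. By Markov's inequality, $\mathbb E|1-\Lambda(\eta)|=O(t^r)$ for every $r$. On the support of $\Lambda(\eta)$,
$$e^{i|\zeta|H}=\frac{\partial_Ze^{i|\zeta|H}}{i|\zeta|\sigma(1+\eta)}.$$
Integrating by parts $r$ times in $Z$ gives
$$\big|\mathbb E\,\Lambda(\eta)e^{i|\zeta|H}\big|\le C(|\zeta|\sigma)^{-r}\le C|\zeta|^{-3r/4}.$$
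The remainder $\mathcal R$ contributes $O(|\zeta|^{1-J/4})$. Since $r$ and $J$ are arbitrary, (6.1) follows.

The moments of $Y_h$ are bounded, so all derivatives of its characteristic function are bounded. Interpolating with (6.1) on unit balls shows that these derivatives also decrease rapidly, uniformly in $h$. Hence the densities $\rho_h$ exist and form a bounded set in the Schwartz space.

By Theorem 1, $\langle\rho_h,\varphi\rangle$ has an expansion for every Schwartz function $\varphi$. Its coefficients are successive pointwise limits of tempered distributions. By the Banach–Steinhaus theorem, they are tempered distributions. The constant term is the law of $(u(T,x_i))_{i\le d}$.

Let $\mathcal N=1+|y|^2-\Delta$, and put $\|\rho\|_{[s]}=\|\mathcal N^s\rho\|_{L^2}$. For $s\ge0$ these norms define the Schwartz topology. Fix $s>0$ and $R>1$ with $R\notin\frac12\mathbb N$. Let $P(h)$ be the distributional expansion truncated to $k<R$. The Banach–Steinhaus theorem gives $s_0\ge0$ such that
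$$\|\rho_h-P(h)\|_{[-s_0]}\le Ch^R.$$

For small $h_*$, let $\Pi$ be the spectral projection onto $\{\mathcal N\le h_*^{-1/(s+s_0)}\}$. For all $h\le h_*$,
$$\|\rho_h-\Pi P(h)\|_{[s]}\le\|(1-\Pi)\rho_h\|_{[s]}+Ch_*^{-1}h^R\le Ch_*^{R-1}.$$
The last inequality uses the boundedness of $\rho_h$ in the Schwartz space.

Lemma 4 now gives an expansion in the norm $\|\cdot\|_{[s]}$ to every order less than $R-1$. By uniqueness, its coefficients are the distributional ones. Since $s$ and $R$ are arbitrary, the theorem follows. ∎

## 7. Three examples

**The leading coefficient can be nonzero.** Take scheme (E) with $f=0$, $g=1$, $u_0=0$ and $\Phi_0(V)=V(0)^2$. With $\zeta$ denoting the Riemann zeta function,
$$A(h)=\tau\sum_{n=1}^M\bar p_{2n\tau}(0)=A(0)+\frac{\zeta(1/2)}{\sqrt{8\pi}}\sqrt\tau+O(\tau).$$

**Some restriction on the observables is necessary.** For the same equation and scheme, take
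$$\Phi(V)=\sum_{k\ne0}c_k|\hat V(k)|^2,\qquad c_k=c_{-k}\in\{0,1\}.$$
This is a bounded quadratic form on $L^2(\mathbb T)$. Summing a geometric series shows that its weak error is $-\sum_kc_ke_k(\tau)$, with $e_k(\tau)\asymp\min(\tau,k^{-2})$. Let $c_k$ be alternately $0$ and $1$ on ranges whose endpoints grow sufficiently fast. Then $\tau^{-1/2}$ times the error is bounded but has no limit. So even a first-order expansion fails.

**Logarithms occur.** Take scheme (L) with $f=0$, $g(u)=u$, $u_0=1$ and $\Phi_0(V)=(\int V)^3$. Write $A_\kappa(h)$ for the expectation when $\mathbb E\xi^3=\kappa$, and put $\epsilon^2=\lambda h$.

Run three independent stationary $K$-walks on $X_h$ at times $0,\dots,M-1$. Let $n_2$ and $n_3$ count the times at which exactly two, respectively all three, coincide. Iterating (1.2) gives
$$A_\kappa(h)=\mathbb E\big[(1+\epsilon^2)^{n_2}(1+3\epsilon^2+\kappa\epsilon^3)^{n_3}\big].$$
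For small $h$, the second difference $D=A_1+A_{-1}-2A_0$ therefore satisfies
$$\epsilon^6\,\mathbb E[n_3(n_3-1)]\le D(h)\le\epsilon^6\,\mathbb E\big[n_3^2(1+4\epsilon^2)^{n_2+n_3}\big].$$

A triple meeting at a given time has probability $h^2$. Given one, the probability of another $n$ steps later is $\sum_x\pi_n(x)^3$, where $\pi_n=h\bar G_h(n\tau,\cdot)$. This lies between $(\sum_x\pi_n(x)^2)^2$ and $(\max\pi_n)^2$, so it is comparable to $1/n$ for $1\le n\le M$. The Markov property gives
$$\mathbb E[n_3(n_3-1)]\asymp\log M,\qquad\mathbb E\,n_3^4\le C\log^3M.$$

Let $n_{12}$ count the meetings of the first two walks. By Hölder's inequality, for small $h$,
$$\mathbb E(1+4\epsilon^2)^{2(n_2+n_3)}\le\mathbb E(1+25\epsilon^2)^{n_{12}}.$$
The right side is the second moment of $\int U_M\,d\mu_h$ for $g(u)=5u$, so it is bounded by Lemma 6. The Cauchy–Schwarz inequality now yields
$$ch^3|\log h|\le D(h)\le Ch^3|\log h|^{3/2}.$$
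By Theorem 1, the coefficient of $h^3\log h$ is therefore nonzero for at least one of the three noise laws.
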